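\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\tim}{\mathrm{time}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\cost}{\mathrm{cost}}

\begin{document}

\title{Vehicle Routing with Pickup and Delivery:\\[1mm] Almost Polynomial Hardness and an Approximation Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how well vehicle routing with pickup and delivery, time windows, and time-dependent travel times can be approximated.

First, we prove that it is NP-hard to approximate the number of vehicles needed for $n$ items within a factor $n^{c/\log\log n}$, for a constant $c>0$. The same holds for the total working time and the total distance. The bound applies already to a single road with constant speed and no capacities, even if the algorithm may use much faster vehicles than the optimum. The proof is based on a new proof system for NP with two provers and many rounds, which has logarithmic total communication and almost polynomially small error.

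Next, we give an $O(n^{1/3+\varepsilon})$-approximation algorithm for arbitrary road networks with time-dependent travel times. Its running time is polynomial in the input size and the number of time steps.
\end{abstract}

\section{Introduction}

Large vehicle routing problems are solved by heuristics. Blauth, Held, M\"uller, Schlomberg, Traub, Tr\"obst, and Vygen \cite{Blauth} developed one for a model with pickups, deliveries, time windows, and time-dependent travel times. They observed that such problems are APX-hard and that guarantees are available only in restricted models. For their own model, this leaves room for any approximation ratio between a constant and the trivial ratio $n$. We show that the best possible ratio is at least almost polynomial, and at most about $n^{1/3}$.

\subsection{Problem description}

We use the basic model of \cite{Blauth} and measure time in integer steps $0,\dots,t_{\max}$. A \emph{road network} is a digraph in which every arc has a non-decreasing \emph{arrival time function} $a$ with $a(t)\ge t$. A vehicle that enters the arc at time $t$ reaches its head at time $a(t)$. One vertex is the \emph{depot}.

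An \emph{instance} consists of a road network and $n\ge2$ \emph{items}. Every item has two \emph{actions}, its pickup and its delivery. Every action has a vertex, a duration, and a time window in which it must begin.

A \emph{tour} starts and ends at the depot. In between, the vehicle drives, waits, and performs actions. The tour \emph{serves} an item if it performs the pickup and later the delivery. Since an action can be replaced by waiting, items can be dropped from a tour without changing its start and end time.

We look for a set of tours that serves all items. There is no limit on the number of vehicles, and we assume that each item can be served on its own. So feasibility is not an issue. Our basic objective is the number of tours, which is the primary objective of the benchmarks of Li and Lim \cite{LiLim}. More generally, a tour from time $t$ to time $t'$ can have a given cost $\cost(t,t')\in\mathbb{Q}_{\ge0}\cup\{\infty\}$. This covers fixed costs, wages, overtime, and work time limits. All logarithms other than $\ln$ have base~2.

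\subsection{Outline and contributions}

Our main result says that, unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time algorithm has approximation ratio $n^{c/\log\log n}$ (Theorem~\ref{thm:hardness}). If NP cannot be solved in subexponential time, the bound rises to $n^{c/\log\log\log n}$.

The idea is to view the pickup phase and the delivery phase of a tour as two provers who cannot communicate. Hardness proofs usually ask each prover a single question. However, a vehicle takes decisions on many time scales, and a decision on a coarse scale binds it on all finer scales. Hence it behaves like a prover who is questioned in many rounds and cannot revise earlier answers.

First, in Section~\ref{sec:game}, we show that many rounds allow for a very small error. For a 3-SAT formula with $\nu$ variables, we construct a two-prover game with $O(\log\nu)$ bits of randomness and communication in total and error $2^{-\log\nu/\log\log\nu}$ (Theorem~\ref{thm:game}). The new observation is that the steps of a repeated proof composition can be assigned to two provers in alternation. Every step needs a secret, but the prover from whom it is kept may learn it in a later round.

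Next, in Section~\ref{sec:routing}, we turn such a game into a routing instance on a single road. Questions become the digits of a time, and answers become the digits of a position. The hardness persists if the algorithm may drive $n^{c/\log\log n}$ times faster. In planar road networks it holds even without time windows (Corollary~\ref{cor:planar}).

In Section~\ref{sec:algorithm} we present an $O(n^{1/3+\varepsilon})$-approximation algorithm for the general problem (Theorem~\ref{thm:algorithm}). Its running time depends polynomially on $t_{\max}$. Our hard instances have $t_{\max}=n^{O(1)}$, so the two bounds concern the same problem.

\subsection{Related work}

Deciding whether one vehicle can meet all time windows is NP-hard \cite{Savelsbergh}. Serving as many customers as possible with one vehicle is the orienteering problem with time windows \cite{Bansal,ChekuriPal}. Zhao and Xiao \cite{ZXwindows} recently showed that its approximability is $\Theta(\sqrt{\log n/\log\log n})$, unless NP can be solved in subexponential time. With greedy covering, their algorithm gives ratio $O(\log^{3/2}n)$ for our problem if travel times are constant and all items are preloaded at the depot. Our lower bound therefore separates this case sharply from general pickup and delivery. For time-dependent orienteering, see Fomin and Lingas \cite{FominLingas}.

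The closest results on pickup and delivery concern the dial-a-ride problem, which has a vehicle capacity but no time windows. Gupta, Hajiaghayi, Nagarajan, and Ravi \cite{Gupta} approximated it by means of the Erd\H{o}s--Szekeres theorem and a product space, and we use this idea too. Zhao and Xiao \cite{ZXride} improved the ratio. They also proved a lower bound of $n^{1/(\log\log n)^{O(1)}}$ for $n$ locations. That bound assumes the exponential time hypothesis, a refutation of which has since been announced \cite{ETH}. For our problem we know of no earlier superpolylogarithmic NP-hardness, and of no earlier nontrivial guarantee.

Two-prover proof systems go back to \cite{BGKW}. For one-round games of size $N$, the classical results give error $2^{-\log^{1-\varepsilon}N}$ under quasi-polynomial reductions \cite{Raz} and any inverse polylogarithmic error under polynomial reductions \cite{MR,DS}. The sliding scale conjecture \cite{BGLR} asks for polynomially small error. Dinur, Harsha, and Kindler \cite{DHK} reached such errors with $(\log\log N)^{O(1)}$ queries. An item has only two actions, so we cannot afford more than two provers.

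Our game is built from known algebraic tools. These are proof composition \cite{AroraSafra,DH}, degree reduction by substituting powers of variables \cite{DFKRS}, the arithmetization of \cite{BenSassonSudan}, and the low-degree test \cite{AroraSudan,HKSS}. Decoding one random polynomial instead of a list, so that errors merely add up, is an idea from \cite{DHK}. Conflicts between transcripts were introduced in \cite{FGLSS}. Feige and Kilian \cite{FeigeKilian} showed that randomizing the honest proof yields hardness of covering problems.

\section{A game with two provers and many rounds}\label{sec:game}

We write the conversation with each prover as a word.

\begin{definition}
A \emph{game} consists of a prime field $\F=\{0,\dots,p-1\}$, a length $\Lambda$, a finite set $R$ of \emph{random strings}, and the following data.
\begin{enumerate}
\item For each of two provers, the positions $1,\dots,\Lambda$ are divided into \emph{question positions} and \emph{answer positions}. A \emph{transcript} is a pair of words in $\F^\Lambda$, one for each prover.
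\item Every $\omega\in R$ prescribes the entries at all question positions, and a set $A(\omega)$ of \emph{accepted} transcripts with these entries. All sets $A(\omega)$ have the same size $K$.
\end{enumerate}
A \emph{strategy} specifies every answer entry of either prover as a function of the preceding question entries of that prover. So it produces one transcript for every $\omega$. The \emph{value} of the game is the maximum, over all strategies, of the fraction of $\omega\in R$ for which this transcript is accepted. The game is \emph{evenly winnable} if there is a random strategy whose transcript is uniformly distributed on $A(\omega)$ for every $\omega\in R$.
\end{definition}

\subsection{Low-degree polynomials}

Unless stated otherwise, degree means total degree. We often use the Schwartz--Zippel lemma: a nonzero polynomial of degree $D$ vanishes with probability at most $D/s$ if its variables are drawn independently and uniformly from sets of size at least $s$. The only deep result that we need is the following special case of the multivariate low-degree test in \cite{HKSS}.

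\begin{theorem}[Harsha, Kumar, Saptharishi, Sudan \cite{HKSS}]\label{thm:ldt}
There is a constant $\kappa>0$ with the following property. Let $f\colon\F^M\to\F$ and $(D/p)^\kappa<\delta<\frac13$. Assign to every line in $\F^M$ a polynomial of degree at most $D$ on this line. Suppose that, for a uniformly random line and point on it, this polynomial agrees with $f$ with probability at least $3\delta$. Then some $M$-variate polynomial of degree at most $D$ agrees with $f$ on at least a $2\delta$ fraction of $\F^M$.
\end{theorem}

Let $\mathcal{L}(f,D)$ be the list of all polynomials of degree at most $D$ that agree with $f$ on at least a $\delta$ fraction of the points, in some fixed order. A point is \emph{explained} if a member of the list agrees with $f$ there. The next lemma is a standard consequence.

\begin{lemma}\label{lem:list}
Let $f\colon\F^M\to\F$, $D\ge1$, $(D/p)^\kappa<\delta<\frac13$, and $p\ge5D/\delta^2$. Then $|\mathcal{L}(f,D)|\le2/\delta$. Moreover, let $(\alpha,\beta)$ be uniform in $\F^M\times\F^M$, let $\psi$ be any random univariate polynomial of degree at most $D$, and let $t\in\F$ be uniform and independent of $(\alpha,\beta,\psi)$. Then
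\[
\Pr\bigl[\psi(t)=f(\alpha+t\beta)\text{ and }\alpha+t\beta\text{ is not explained}\bigr]\le4\delta .
\]
\end{lemma}

\begin{proof}
Suppose that the list has $j=\lfloor2/\delta\rfloor+1\le3/\delta$ distinct members. Any two agree on at most a $D/p$ fraction of the points. So they explain a fraction of at least $j\delta-j^2D/(2p)>1$, which is impossible.

Now suppose that the probability exceeds $4\delta$. We have $\Pr[\beta=0]\le\delta$, and given $\beta\ne0$ the line $\alpha+\F\beta$ is uniformly distributed. Assign to each line a polynomial of degree at most $D$ that agrees with $f$ on the most unexplained points. This assignment agrees with $f$ at an unexplained point with probability at least $3\delta$.

Let $f'(z):=z_1^{D+1}$ at explained points $z$ and $f'(z):=f(z)$ elsewhere. By Theorem~\ref{thm:ldt}, some polynomial $G$ of degree at most $D$ agrees with $f'$ on a $2\delta$ fraction of the points. It agrees with $z_1^{D+1}$ on a fraction of at most $(D+1)/p\le\delta$. Hence at least a $\delta$ fraction of all points are unexplained points at which $G$ agrees with $f$. But then $G$ belongs to the list and explains them, a contradiction.
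\end{proof}

\subsection{Describing the game}

We are given a 3-SAT formula with $\nu$ variables and an integer $\lambda\ge\log\nu/\log\log\nu$. We assume throughout that $\nu$ is sufficiently large. Our goal is error $2^{-\lambda}$.

\paragraph{Parameters.}
Let
\[
m:=\lceil\log\log\nu\rceil,\quad h:=\lceil\nu^{1/m}\rceil,\quad \ell:=3m+3,\quad k:=\ell+3,\quad d_0:=3k\ell h .
\]
Then $2\le h\le2^\lambda$ and $d_0\le\min\{\nu,4^\lambda\}$. For $i\ge1$ let
\[
h_i:=\lfloor\sqrt{d_{i-1}}\rfloor+1,\qquad d_i:=4(h_i-1),
\]
and let $L\ge1$ be minimal with $d_L\le32$. Since $d_i\le4\sqrt{d_{i-1}}$, induction gives $\log d_i\le4+2^{-i}\log d_0$. Hence $L\le m$.

The numbers $d_i$ will bound the degrees used by honest provers. For dishonest provers we use $D_{L+1}:=64$ and $D_i:=h_iD_{i+1}$ for $i=L,\dots,1$. As $h_i\le d_i$, we have $D_1\le64\cdot16^Ld_0=2^{O(\lambda)}$. Let $\delta:=4^{-\lambda}$, and let $p$ be the smallest prime with
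\begin{equation}\label{eq:prime}
(D_1/p)^\kappa<\delta\qquad\text{and}\qquad p\ge100\,k\,d_0D_1/\delta^2 .
\end{equation}
Then $2^\lambda\le p\le2^{O(\lambda)}$.

\paragraph{The formula.}
Let $H:=\{0,\dots,h-1\}\subseteq\F$ and $\chi(X):=\prod_{a\in H}(X-a)$. We identify the variables with distinct points of $H^m$. We write vectors in $\F^\ell$ as
\[
r=(r_1,\dots,r_\ell)=(u_1,u_2,u_3,b_1,b_2,b_3)\qquad\text{with }u_j\in\F^m,\ b_j\in\F .
\]
For $r\in H^\ell$, let $E(r):=1$ if the formula has the clause ``$u_j$ has truth value $b_j$ for some $j\in\{1,2,3\}$'', and $E(r):=0$ otherwise. Extend $E$ to a polynomial of degree less than $h$ in each variable. For an $m$-variate polynomial $W$, let
\[
\Phi_W(r):=E(r)\prod_{j=1}^3\bigl(W(u_j)-b_j\bigr).
\]
If $W$ extends a satisfying assignment, then $\Phi_W$ vanishes on $H^\ell$. Conversely, if $\Phi_W$ vanishes on $H^\ell$, we satisfy the formula by setting exactly the variables $u$ with $W(u)=1$ to true.

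With $r$ we associate $k$ points in $\F^{\ell+3}$, namely $P_j:=(0,u_j,0,\dots,0)$ for $j=1,2,3$ and $P_{3+j}:=(j,r,0,0)$ for $j=1,\dots,\ell$. The provers will claim that a polynomial takes values $y_1,\dots,y_k$ at these points, and we will check that
\begin{equation}\label{eq:check}
E(r)\prod_{j=1}^3(y_j-b_j)=\sum_{j=1}^{\ell}\chi(r_j)\,y_{3+j}.
\end{equation}

\paragraph{The random string.}
We draw
\[
\omega=(r,\ \alpha_0,\beta_0,x_0,\ \alpha_1,\beta_1,x_1,\ \dots,\ \alpha_L,\beta_L,x_L)
\]
with independent components, each uniform on the following range. The vector $r\in(\F\setminus H)^\ell$ has pairwise distinct entries; by \eqref{eq:prime}, at least half of all vectors in $\F^\ell$ qualify. We have $\alpha_0,\beta_0\in\F^{\ell+3}$, and $\alpha_i,\beta_i\in\F^6$ for $i\ge1$. Finally, $x_i=(s_i,t_i)\in(\F\setminus\{0,\dots,k\})\times\F$. We also write $x_{-1}:=r$.

Let $\Omega$ be the set of all these strings. Let $R$ consist of those in which, for every $i$, the last two coordinates of $\alpha_i$ and of $\beta_i$ form a basis of $\F^2$. This excludes a fraction of at most $2(L+1)/p$, so $|R|\ge|\Omega|/2$.

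\paragraph{The steps.}
The game has steps $0,\dots,L$. Each step replaces the current claim by a claim about a polynomial of smaller degree. For $i\ge1$, the claim of step $i$ is that a polynomial has value $v_i$ at the point $\pi_i(x_{i-1})$, where
\[
\pi_i(S,T):=(S,S^{h_i},T,T^{h_i},0,0).
\]
For step 0, let $I_0(S)$ and $J_0(S)$ be the interpolants of degree less than $k$ with $I_0(j)=P_j$ and $J_0(j)=y_j$ for $j=1,\dots,k$, and let $Z_0(S):=\prod_{j=1}^k(S-j)$. For $i\ge1$, let $I_i:=\pi_i(x_{i-1})$ and $J_i:=v_i$ be constant, and let $Z_i(S):=S$. In all cases, the surface
\[
\gamma_i(S,T):=I_i(S)+Z_i(S)\,(\alpha_i+T\beta_i)
\]
passes through the points of the claim. We ask for the value $a_i\in\F$ at the point $z_i:=\gamma_i(x_i)$ and define
\begin{equation}\label{eq:next}
v_{i+1}:=\frac{a_i-J_i(s_i)}{Z_i(s_i)} .
\end{equation}

\paragraph{The questions.}
The \emph{context} $C_0$ is empty, and $C_{i+1}:=(C_i,x_{i-1},\alpha_i,\beta_i)$. Thus $C_{i+1}$ is the part of $\omega$ before $x_i$. There are the following questions.
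\begin{itemize}
\item Question $-1$ is $r$. The answer is $(y_1,\dots,y_k)\in\F^k$.
\item For $i=0,\dots,L$, question $i$ is $(C_i,z_i)$. The answer is $a_i\in\F$.
\item Question $L+1$ is $C_{L+1}$. The answer is a polynomial $g_{L+1}$, given by its coefficients, from the space
\[
\mathcal{V}:=\mathrm{span}\{S^{a-1}T^b: 1\le a\le d_L,\ 0\le b\le a\}.
\]
\end{itemize}
We accept if \eqref{eq:check} holds and $g_{L+1}(x_L)=v_{L+1}$.

The first prover gets the even questions and the second prover gets the odd questions, each in increasing order. The crucial point is that \emph{the context $C_i$ determines question $i-2$}. Indeed, for $i\ge2$ it contains $C_{i-1}$ and $x_{i-2}$, and hence determines $C_{i-2}$, $\gamma_{i-2}$, and $z_{i-2}$. Moreover, $C_1$ contains $r$. So a prover gains nothing by remembering earlier questions: in every strategy, the answer to question $i$ is a function of question $i$ alone.

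When writing the conversations as words, we omit those components of a context that were part of the same prover's previous context. The words then have length $O(\ell+L)=O(m)$. We pad them to a common length $\Lambda$ by appending zero questions.

For every $\omega$, an accepted transcript arises from a free choice of
\begin{equation}\label{eq:free}
(y_j)_{j\ne4},\qquad a_0,\dots,a_{L-1},\qquad g_{L+1}.
\end{equation}
The two checks then determine $y_4$ (because $\chi(r_1)\ne0$) and $a_L$. So all sets $A(\omega)$ have the same size, and we have defined a game.

\subsection{Satisfiable formulas}

\begin{lemma}\label{lem:yes}
If the formula is satisfiable, the game is evenly winnable.
\end{lemma}

\begin{proof}
We describe a random strategy. Its random choices, called masks, are independent and are made before the game starts.

Let $W^*$ extend a satisfying assignment and have degree less than $h$ in each variable. Let $W:=W^*+\chi(X_1)\mu(X_1)$, where $\mu$ is a uniformly random polynomial of degree at most 2. Then $\Phi_W$ has degree at most $2\ell h$ and vanishes on $H^\ell$. Division by $\chi(r_1),\dots,\chi(r_\ell)$ leaves a remainder that has degree less than $h$ in each variable and vanishes on $H^\ell$, and so is zero. Hence
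\[
\Phi_W(r)=\sum_{j=1}^\ell\chi(r_j)Q_j(r)
\]
for polynomials $Q_j$ of degree at most $2\ell h$. For $j=2,\dots,\ell$ we draw $\mu_j\in\F$ uniformly, add $\mu_j\chi(r_1)$ to $Q_j$, and subtract $\mu_j\chi(r_j)$ from $Q_1$. This preserves the identity.

Interpolating in the first coordinate yields a polynomial $G_0$ on $\F^{\ell+3}$ of degree at most $3\ell h$ with
\[
G_0(0,r,0,0)=W(r_1,\dots,r_m)\qquad\text{and}\qquad G_0(j,r,0,0)=Q_j(r)\quad(j=1,\dots,\ell).
\]
We add to $G_0$ a uniformly random linear form in the last two coordinates. The answers $y_j:=G_0(P_j)$ satisfy \eqref{eq:check}.

Now suppose that $G_i$ is determined by $C_i$ and the masks and that it satisfies the claim of step $i$. We answer $a_i:=G_i(z_i)$. The polynomial $G_i\circ\gamma_i-J_i$ vanishes identically in $T$ whenever $S$ is a root of $Z_i$. Therefore
\[
g_{i+1}:=(G_i\circ\gamma_i-J_i)/Z_i
\]
is a polynomial. It is determined by $C_{i+1}$ and the masks, and its degree in each variable is at most $d_i$. By \eqref{eq:next}, we have $g_{i+1}(x_i)=v_{i+1}$.

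If $i<L$, we write each exponent in $g_{i+1}$ with two digits in base $h_{i+1}$. This gives a polynomial $G_{i+1}$ in the first four coordinates, of degree at most $d_{i+1}$, with $G_{i+1}\circ\pi_{i+1}=g_{i+1}$. We add to it a mask in the last two coordinates. This is a uniformly random linear form if $i+1<L$. If $i+1=L$, it is a uniformly random polynomial of degree at most $d_L$ without constant term. The mask vanishes on the image of $\pi_{i+1}$, so $G_{i+1}$ satisfies the claim of step $i+1$.

Finally, consider
\[
F(U,V):=G_L(I_L+U\alpha_L+V\beta_L)-v_L .
\]
This polynomial has degree at most $d_L$ and no constant term. The map $F\mapsto F(S,ST)/S$ is a bijection from such polynomials to $\mathcal{V}$, and it sends our $F$ to $g_{L+1}$. So $g_{L+1}$ is a legal answer, and the transcript is accepted.

It remains to show that the entries \eqref{eq:free} are uniform and independent for every fixed $\omega\in R$. We reveal the masks in order; each group of entries below is unaffected by later masks. The first coordinates of $u_1,u_2,u_3$ are distinct and lie outside $H$, so $\mu$ makes $(y_1,y_2,y_3)$ uniform. Then $\mu_2,\dots,\mu_\ell$ make $(y_5,\dots,y_k)$ uniform. The last two coordinates of $z_i$ are those of $Z_i(s_i)(\alpha_i+t_i\beta_i)$, and they are not both zero because $\omega\in R$. So the mask of $G_i$ makes $a_i$ uniform for $i<L$. The mask of $G_L$ enters $F$ through an invertible linear substitution, again because $\omega\in R$. It therefore makes $F$ and $g_{L+1}$ uniform.
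\end{proof}

\subsection{Unsatisfiable formulas}

We fix an arbitrary strategy and let $\omega$ be uniform in $\Omega$. We can write $a_i=f_{i,C_i}(z_i)$ for functions $f_{i,C_i}$. By induction and \eqref{eq:next}, $J_i$ is determined by $C_{i+1}$, and $v_{i+1}$ is determined by $(C_{i+1},x_i)$.

We decode one polynomial from every answer. For $i=0,\dots,L$, let $\mathcal{L}_i:=\mathcal{L}(f_{i,C_i},D_{i+1})$. Let $\hat G_i$ be the first member of $\mathcal{L}_i$ with $\hat G_i(z_i)=a_i$, or zero if there is none. Let $\hat g_i:=\hat G_i\circ\pi_i$ for $1\le i\le L$, and let $\hat g_{L+1}$ be the answer to the last question. Then $\hat g_i$ has degree at most $D_i$.

Given $C_i$ and $x_{i-1}$, the point $z_i$ is uniformly distributed, because it contains the summand $Z_i(s_i)\alpha_i$. Hence $x_{i-1}$ is independent of $(C_i,z_i)$, and this pair determines $\hat G_i$. Moreover, $\hat g_{L+1}$ is determined by $C_{L+1}$. We obtain:
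\begin{equation}\label{eq:independent}
\begin{split}
&r\text{ is independent of }\hat G_0,\text{ and}\\
&x_i\text{ is independent of }(C_{i+1},\hat g_{i+1})\text{ for }i=0,\dots,L.
\end{split}
\end{equation}

For $1\le i\le L+1$, let $\mathcal{E}_i$ be the event that $\hat g_i(x_{i-1})=v_i$. Let $\mathcal{E}_0$ be the event that $\hat G_0(P_j)=y_j$ for all $j$.

\begin{lemma}\label{lem:step}
For $i=0,\dots,L$ we have $\Pr[\mathcal{E}_{i+1}\setminus\mathcal{E}_i]\le5\delta$.
\end{lemma}

\begin{proof}
Let $\Psi(S,T):=J_i(S)+Z_i(S)\,\hat g_{i+1}(S,T)$. By \eqref{eq:next}, the event $\mathcal{E}_{i+1}$ says that $\Psi(x_i)=a_i$. Note that $\Psi$, $\gamma_i$, and $\mathcal{L}_i$ are determined by $(C_{i+1},\hat g_{i+1})$. We bound two bad events.

The first is that $\Psi(x_i)=a_i$ but $z_i$ is not explained by $\mathcal{L}_i$. Condition on $C_i$, which fixes $f_{i,C_i}$, and let
\[
\alpha:=I_i(s_i)+Z_i(s_i)\alpha_i,\qquad\beta:=Z_i(s_i)\beta_i,\qquad\psi(T):=\Psi(s_i,T).
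\]
The pair $(\alpha,\beta)$ is uniform because $(\alpha_i,\beta_i)$ is independent of $(C_i,x_{i-1},s_i)$. The degree of $\psi$ is at most $D_{i+1}$. By \eqref{eq:independent}, $t_i$ is uniform and independent of $(\alpha,\beta,\psi)$. Since $z_i=\alpha+t_i\beta$, Lemma~\ref{lem:list} bounds the probability by $4\delta$.

The second is that, for some $G\in\mathcal{L}_i$, the polynomial $G\circ\gamma_i-\Psi$ is nonzero but vanishes at $x_i$. Its degree is at most $(k+1)D_1$. Condition on $(C_{i+1},\hat g_{i+1})$. By \eqref{eq:independent} and \eqref{eq:prime}, the probability is at most
\[
\frac2\delta\cdot\frac{(k+1)D_1}{p-k-1}\le\delta .
\]

Suppose that $\mathcal{E}_{i+1}$ holds and neither bad event occurs. Then $\hat G_i\in\mathcal{L}_i$ and $\hat G_i(\gamma_i(x_i))=a_i=\Psi(x_i)$. Hence $\hat G_i\circ\gamma_i=\Psi$ as polynomials. Substituting the roots of $Z_i$ for $S$ yields $\mathcal{E}_i$.
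\end{proof}

\begin{lemma}\label{lem:no}
If the formula is unsatisfiable, the value of the game is at most $2^{-\lambda}$.
\end{lemma}

\begin{proof}
Let $G$ be any polynomial on $\F^{\ell+3}$ of degree at most $D_1$. Substitute $G(P_j)$ for $y_j$ in \eqref{eq:check}. The difference of the two sides becomes a polynomial $\Delta_G$ in $r$ of degree at most $\ell h+3D_1$. On $H^\ell$ it equals $\Phi_W$ for $W(u):=G(0,u,0,\dots,0)$. As the formula is unsatisfiable, $\Delta_G$ is nonzero. Now $r$ is uniform on at least half of $\F^\ell$ and independent of $\hat G_0$. Therefore
\[
\Pr[\Delta_{\hat G_0}(r)=0]\le2(\ell h+3D_1)/p\le\delta .
\]
If we accept, then $\mathcal{E}_{L+1}$ holds. If $\mathcal{E}_0$ holds as well, then $\Delta_{\hat G_0}(r)=0$. By Lemma~\ref{lem:step}, we accept with probability at most $5(L+1)\delta+\delta$. Restricting $\omega$ to $R$ at most doubles this, and $(10L+12)\,4^{-\lambda}\le2^{-\lambda}$.
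\end{proof}

Random strings and transcripts consist of $O(m)$ field elements, and $|R|\ge p^m$. We can find $p$, evaluate $E$, and list all accepted transcripts by brute force in time $p^{O(m)}$. Altogether we have proved the following.

\begin{theorem}\label{thm:game}
There is a constant $C$ with the following property. Given a 3-SAT formula with $\nu\ge C$ variables and an integer $\lambda\ge\log\nu/\log\log\nu$, let $N:=2^{\lambda\log\log\nu}$. In time $N^{O(1)}$ we can construct a game with $N\le|R|K\le N^C$, $p\ge2^\lambda$, and $p^\Lambda\le N^C$ such that
\begin{enumerate}
\item if the formula is satisfiable, the game is evenly winnable, and
\item otherwise its value is at most $2^{-\lambda}$.\hfill\qed
\end{enumerate}
\end{theorem}

\section{Turning games into routing instances}\label{sec:routing}

Take the game of Theorem~\ref{thm:game}. We create one item for every $\omega\in R$ and every transcript in $A(\omega)$, so $n=|R|K$. The word of the first prover will describe the pickup, and the word of the second prover will describe the delivery.

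\subsection{Covering transcripts by strategies}

Two words of the same prover \emph{conflict} if they differ and their first difference is at an answer position. A set of items is \emph{consistent} if it contains no conflicting words for either prover.

\begin{lemma}\label{lem:cover}
If the formula is satisfiable, the items can be covered by at most $2K\ln n$ consistent sets. Otherwise at least $2^\lambda K$ consistent sets are needed.
\end{lemma}

\begin{proof}
The items whose transcripts are produced by one strategy form a consistent set. In the first case, draw $\lfloor K\ln n\rfloor+1$ independent copies of the random strategy. Each item is missed by each copy with probability $1-1/K$, and so by all copies with probability less than $1/n$. Hence some outcome covers all items.

Now consider any consistent set. Suppose that two of its words of the same prover agree at all question positions before an answer position $j$. Then they agree at $j$, since otherwise their first difference would be at an answer position. So one strategy produces the transcripts of all items in the set. In the second case, the set therefore has at most $2^{-\lambda}|R|$ items.
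\end{proof}

\subsection{A single road}

Let $\sigma:=2^\lambda$, $\Gamma:=8\sigma p$, and $U:=\Gamma^{\Lambda+1}$. Then $U\le p^{3\Lambda+3}=n^{O(1)}$. We read the entries of a word $w$ as integers and define
\[
\tim(w):=\sum_{\text{question positions }j}w_j\,\Gamma^{\Lambda+1-j},\qquad
\pos(w):=\sum_{\text{answer positions }j}w_j\,\Gamma^{\Lambda+1-j}.
\]
Both numbers lie in $\{0,\dots,U-1\}$.

\begin{lemma}\label{lem:digits}
For two words of the same prover, let $\Delta_{\tim}$ and $\Delta_{\pos}$ be the absolute differences of these numbers. If the words conflict, then $\Delta_{\pos}>\sigma(\Delta_{\tim}+1)$. Otherwise $\Delta_{\pos}\le\Delta_{\tim}$.
\end{lemma}

\begin{proof}
This is clear for equal words. Otherwise let the first difference be at position $j$, and let $b:=\Gamma^{\Lambda+1-j}\ge\Gamma$. The later positions change each difference by at most $(p-1)b/(\Gamma-1)\le b/(8\sigma)$. If $j$ is a question position, then $\Delta_{\tim}\ge\frac78b\ge\Delta_{\pos}$. If $j$ is an answer position, then $\Delta_{\pos}\ge\frac78b$, whereas $\sigma(\Delta_{\tim}+1)\le\frac18b+\sigma\le\frac14b$.
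\end{proof}

We are ready for our main result. As usual, $\mathrm{SUBEXP}$ denotes the class of problems that can be solved in time $2^{O(s^\varepsilon)}$ on inputs of size $s$, for every $\varepsilon>0$.

\begin{theorem}\label{thm:hardness}
There is a constant $c>0$ such that it is NP-hard to approximate the minimum number of tours within a factor $n^{c/\log\log n}$. Unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$, no polynomial-time algorithm achieves the factor $n^{c/\log\log\log n}$.

Both statements hold if the road network is a path with constant travel times, all actions have duration zero, and $t_{\max}=n^{O(1)}$. They remain true if the vehicles of the algorithm are faster than those of the optimum by the respective factor. They also hold for every nonzero, nonnegative combination of the number of tours, their total duration, and their total distance.
\end{theorem}

\begin{proof}
The road has vertices $0,\dots,2U$, and each of its edges has length and travel time 1 in both directions. The depot is 0, and $t_{\max}:=7U$. An item with transcript $(w,w')$ is picked up at vertex $U+\pos(w)$, in a window that opens at time $2U+\tim(w)$. It is delivered at vertex $U+\pos(w')$, in a window that opens at time $4U+\tim(w')$. All windows have length 1.

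Every consistent set can be served by one tour that performs each action when its window opens. Lemma~\ref{lem:digits} leaves enough time between consecutive pickups and between consecutive deliveries. Moreover, the vehicle has at least $2U$ time units to reach the first pickup, $U$ to get from the last pickup to the first delivery, and $2U$ to return.

Conversely, by Lemma~\ref{lem:digits} not even a vehicle of speed $\sigma$ can perform two actions with conflicting words. So every tour serves a consistent set.

Every tour that serves an item has duration and distance at least $U$. For the tours constructed above, both are at most $7U$. By Lemma~\ref{lem:cover}, the optimum for an unsatisfiable formula at speed $\sigma$ exceeds our bound for a satisfiable formula at speed 1 by a factor of at least
\[
\frac{2^\lambda}{14\ln n}\ge2^{\lambda/2},
\]
for each of the objectives. Here we used $\ln n=O(\lambda\log\log\nu)=O(\lambda^2)$.

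Let $c:=1/(5C)$, so that $n^c\le2^{\lambda(\log\log\nu)/5}$. First take $\lambda:=\lceil\log\nu/\log\log\nu\rceil$. Then the reduction runs in polynomial time and $n\ge\nu$. Hence $n^{c/\log\log n}\le2^{\lambda/5}$, which is less than both the gap and $\sigma$.

For the second statement, fix $\varepsilon>0$ and take $\lambda:=\lceil\nu^\varepsilon\rceil$. Since $n\ge2^\lambda$, we have $\log\log\log n\ge\frac12\log\log\nu$ for large $\nu$. Hence $n^{c/\log\log\log n}\le2^{2\lambda/5}$. An algorithm with this ratio would decide 3-SAT in time $2^{O(\nu^\varepsilon\log\log\nu)}$ for every $\varepsilon>0$.
\end{proof}

\subsection{Instances without time windows}

In two dimensions, the length of the working day can take over the role of the time windows.

\begin{corollary}\label{cor:planar}
Both lower bounds on the approximation ratio for the number of tours hold, without the faster vehicles, in undirected planar road networks with constant travel times in which every time window is $[0,t_{\max}]$.
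\end{corollary}

\begin{proof}
Take two copies of the unit grid on $\{0,\dots,2U\}^2$. Three edges with travel time $20U$ form a ring with them. They join the depot to $(0,0)$ in the first grid, $(2U,2U)$ in the first grid to $(0,0)$ in the second, and $(2U,2U)$ in the second grid to the depot. Let $t_{\max}:=68U$. Pickups lie in the first grid and deliveries in the second. An action with word $w$ is placed at
\[
\bigl(\tim(w)+\pos(w),\ U+\tim(w)-\pos(w)\bigr).
\]
Two such points are comparable in the coordinatewise order if and only if $\Delta_{\pos}\le\Delta_{\tim}$. By Lemma~\ref{lem:digits}, this means that their words do not conflict.

A tour that serves an item visits both grids. It has no time to traverse long edges four times, so it goes around the ring once. This leaves at most $4U$ time units, which forces a shortest path between opposite corners in each grid. Such a path can visit a set of points if and only if they are pairwise comparable. Hence the sets that one tour can serve are again exactly the consistent sets.
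\end{proof}

\section{Constructing tours with a guarantee}\label{sec:algorithm}

We return to general instances. A \emph{state} is a pair of a vertex and a time. Driving along an arc and waiting for one time step define the \emph{idle arcs} between states. Performing an action at a permitted time defines a \emph{pickup arc} or a \emph{delivery arc}, labeled with its item.

Our algorithm covers the items greedily. To find a tour that serves many items, we build an auxiliary digraph in which every labeled arc stands for both actions of an item.

\subsection{Collecting items on a walk}

We need a variant of the recursive greedy algorithm of Chekuri and P\'al \cite{ChekuriPal}. Polynomial-time guarantees of this kind are known for general submodular objectives \cite{RZ,Rohwedder}. We include a short proof because we want a ratio that depends only on the number of items.

\begin{lemma}\label{lem:walk}
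Fix an integer $e\ge1$. Let a digraph be given in which each arc is labeled with at most one of $n$ items. Let $X$ be a set of items, and let $t$ be a vertex reachable from a vertex $s$. In polynomial time we can compute an $s$-$t$-walk whose number of distinct labels from $X$ is maximum up to a factor $\varrho=O(n^{2/e})$.
\end{lemma}

\begin{proof}
Let $q:=\lceil n^{1/e}\rceil$. For $i=0,\dots,e$ we define a procedure $\textsc{Find}_i(s,t,X)$. It either fails or returns an $s$-$t$-walk together with a set of exactly $q^i$ items from $X$ on it. It will succeed whenever some $s$-$t$-walk contains $(1+iq)q^i$ distinct items from $X$. For $i=0$ we try all arcs.

For $i\ge1$ we work in rounds $j=0,\dots,q$. In round $j$ we store, for each vertex, at most one walk from $s$ to it, together with a set of $jq^{i-1}$ items. Round 0 stores only the empty walk at $s$. In round $j\ge1$ we consider every vertex $u$ that received a set $Y$ in round $j-1$, and call $\textsc{Find}_{i-1}(u,v,X\setminus Y)$ for every $v$. The first success for $v$ is appended to the walk and set of $u$ and stored at $v$. We return what is stored at $t$ in round $q$, and fail if there is nothing.

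A walk with $(1+iq)q^i$ distinct items from $X$ can be cut into $q$ pieces, each with at least $(1+iq)q^{i-1}$ of them. After deleting any set $Y$ of at most $q^i$ items, each piece still has at least $(1+(i-1)q)q^{i-1}$. By induction, round $j$ stores a walk at the end of the $j$-th piece. So the procedure succeeds.

The recursion has constant depth and polynomial branching. We run it for all $i$ and return the best walk, or any $s$-$t$-walk if all calls fail. If the optimum is positive, let $i$ be maximal such that it is at least $(1+iq)q^i$. Then $i\le e$, we find $q^i$ items, and the optimum is less than $(e+2)q^{i+2}$.
\end{proof}

\subsection{Serving blocks}

Let $u,v,w$ be states such that idle arcs lead from $u$ to $v$ and from $v$ to $w$. A set of items is a \emph{block} for $(u,v,w)$ if all of them can be picked up on a walk from $u$ to $v$ and delivered on a walk from $v$ to $w$. The difficulty is that pickups and deliveries can occur in unrelated orders.

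For large blocks we compute a family of \emph{candidates}; similar greedy partitions are used in \cite{ZXride}. We apply Lemma~\ref{lem:walk} repeatedly to the idle and pickup arcs from $u$ to $v$. Each time we remove the items found, until no item is found anymore. This gives disjoint sets $X_1,X_2,\dots$. Within each $X_a$ we do the same for the idle and delivery arcs from $v$ to $w$. The resulting sets are the candidates. They are pairwise disjoint blocks for $(u,v,w)$.

\begin{lemma}\label{lem:candidates}
If $B$ is a nonempty block for $(u,v,w)$, then the candidates of size at least $\theta:=|B|^2/(8\varrho^2n)$ contain at least $|B|/4$ items in total.
\end{lemma}

\begin{proof}
As long as at least half of $B$ remains, the next set $X_a$ has size at least $|B|/(2\varrho)$. Hence at most $2\varrho n/|B|$ of these sets cover half of $B$. Consider one of them, at the moment when it first yields a set of size less than $\theta$, possibly the empty set. Then fewer than $\varrho\theta$ of its remaining items belong to $B$. So the candidates of size at least $\theta$ contain at least $|B|/2-\varrho\theta\cdot2\varrho n/|B|=|B|/4$ items.
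\end{proof}

The auxiliary digraph $\mathcal{G}$ contains all states and all idle arcs. For every triple $(u,v,w)$ as above, we add three kinds of connections from $u$ to $w$, each with its own inner vertices.
\begin{enumerate}
\item \emph{Delivery in pickup order.} The vertices are pairs of states. An unlabeled arc moves one component along an idle arc. An arc labeled with an item moves the first component along a pickup arc and the second along a delivery arc of this item. There is an arc from $u$ to $(u,v)$ and an arc from $(v,w)$ to $w$.
\item \emph{Delivery in reverse order.} This is the same, but the second component traverses its arcs backwards. There is an arc from $u$ to $(u,w)$ and an arc from $(v,v)$ to $w$.
\item \emph{Candidates.} For every candidate there is a $u$-$w$-path labeled with its items.
\end{enumerate}
The size of $\mathcal{G}$ is polynomial in the input size and $t_{\max}$. The labels collected while passing through one connection form a block. Hence every walk in $\mathcal{G}$ between two depot states yields a tour between these states that serves all its labels. If a label occurs repeatedly, we keep the two actions of one occurrence.

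\begin{lemma}\label{lem:structure}
If a tour serves $g$ items, then $\mathcal{G}$ contains a walk between the same depot states with at least $g/(32\varrho^2n^{1/3}\log(4n))$ distinct labels.
\end{lemma}

\begin{proof}
Number the actions of the tour by $0,\dots,2g-1$. Classify each item by the highest bit in which the numbers of its two actions differ. Some class has $g'\ge g/\log(4n)$ items. Group these by the common bits above that bit. The groups occupy disjoint parts of the tour, and within a group all pickups precede all deliveries. So each group is a block. We follow the tour along idle arcs and pass through one connection for some of these blocks.

Suppose first that blocks of size less than $n^{2/3}$ contain at least $g'/2$ items. By the Erd\H{o}s--Szekeres theorem \cite{ES}, such a block $B$ has at least $\sqrt{|B|}\ge|B|/n^{1/3}$ items that are delivered in pickup order or in reverse order. Using the first two kinds of connections, we collect at least $g'/(2n^{1/3})$ distinct labels.

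Otherwise the blocks of size at least $n^{2/3}$ contain at least $g'/2$ items. We go through them in order and choose a candidate for each. Let $Y$ be the union of the candidates chosen before block $B$. If $|Y|\ge n^{2/3}/8$, we are done because $g\le n$. If not, then $|Y|<|B|/8$. By Lemma~\ref{lem:candidates} and disjointness, some candidate of size at least $\theta$ has at least half of its items outside $Y$. Choosing it adds at least
\[
\frac{|B|^2}{16\varrho^2n}\ge\frac{|B|}{16\varrho^2n^{1/3}}
\]
new labels. Summing over the blocks completes the proof.
\end{proof}

\begin{theorem}\label{thm:algorithm}
For every fixed $\varepsilon>0$, vehicle routing with pickup and delivery, time windows, and time-dependent travel times has a deterministic $O(n^{1/3+\varepsilon})$-approximation algorithm for any tour costs $\cost(t,t')$. Its running time is polynomial in the input size and $t_{\max}$.
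\end{theorem}

\begin{proof}
In each iteration we build $\mathcal{G}$ for the items not yet served. For every start time $t$ and end time $t'\ge t$, we apply Lemma~\ref{lem:walk} between the corresponding depot states. Among the resulting tours that serve an item, we select one of minimum cost per item.

Let $\mathrm{OPT}$ be the optimum cost. If $j$ items remain, some tour of an optimum solution costs at most $\mathrm{OPT}/j$ per remaining item that it serves. By Lemmas~\ref{lem:walk} and~\ref{lem:structure}, our tour is worse by a factor of at most $32\varrho^3n^{1/3}\log(4n)$. Summing over all items bounds the total cost by
\[
32\varrho^3n^{1/3}\log(4n)\,(1+\ln n)\cdot\mathrm{OPT}.
\]
It suffices to choose $e>6/\varepsilon$ in Lemma~\ref{lem:walk}.
\end{proof}

\section{Conclusions}

Unless $\mathrm{P}=\mathrm{NP}$, the best approximation ratio for vehicle routing with pickup and delivery and a polynomial time horizon lies between $n^{c/\log\log n}$ and $O(n^{1/3+\varepsilon})$. In particular, no polynomial-time heuristic for this model can have a polylogarithmic worst-case guarantee. Restricting to a single road, fixing the travel times, or allowing faster vehicles does not change this.

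We have not proved a lower bound of the form $n^c$. By Section~\ref{sec:routing}, one would follow from a version of Theorem~\ref{thm:game} with $N=\nu^{O(1)}$ and error $\nu^{-\Omega(1)}$. It is also open whether the exponent $1/3$ can be lowered, and whether it can be attained when times are encoded in binary.

\end{document}
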